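\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}
\newtheorem*{conj*}{Conjecture}

\newcommand{\BZ}{\mathbb Z}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title[Andreadakis-Johnson filtrations of finite covers]{Finite generation of the Andreadakis-Johnson \\ filtration of a finite cover}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A normal subgroup $R$ of finite index in the free group $F_n$ is again
free, and its Andreadakis-Johnson filtration restricts to the
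automorphisms of $F_n$ which preserve $R$. The first term is the Torelli
group of the corresponding finite cover, that is, the kernel of the
representation studied by Grunewald and Lubotzky. Every term of this
filtration is shown to be finitely generated once $n$ exceeds an explicit
bound. The bound depends only on the deck group $F_n/R$, is at most
quadratic in the logarithm of its order, and is independent of the depth
in the filtration. For a non-trivial normal subgroup of infinite index, no
term is finitely generated. The proof proceeds (1) by showing that the
normal closure of one partial conjugation is finitely generated, (2) by
controlling the quotient with a decomposition modelled on algebraic
$K$-theory, and (3) by descending the filtration with the
Bieri-Neumann-Strebel invariant.
\end{abstract}

\maketitle

\section{Introduction and preliminaries}\label{sec:intro}

Write $F=F_n$ for a free group of rank $n$. Let $R$ be a normal subgroup,
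with quotient map $\pi:F\to G$, and let
$R=\gamma_1R\supset\gamma_2R\supset\cdots$ be its descending central
series. Define
\[
J_R^s=\{\phi\in\Aut F \mid \phi(R)=R,\ \phi \text{ induces the identity on }
R/\gamma_{s+1}R\}.
\]
The choice $R=F$ gives the classical Andreadakis-Johnson filtration
$IA_n=J_n^1\supset J_n^2\supset\cdots$. In general $J_R^1$ is the
\emph{Torelli group of the cover} of a rose determined by $R$. The groups
$J_R^s$ form the \emph{Andreadakis-Johnson filtration of the cover}. This
paper addresses the question of when they are finitely generated.

Earlier results are recalled first.

For the trivial cover, Magnus \cite{Magnus} proved that $IA_n$ is finitely
generated. Cohen, Heap and Pettet \cite{CHP} showed that the ranks of
$H^i(J_n^s)$ grow without bound with $s$ for $1\le i\le n-2$, and
conjectured that these groups are not finitely generated for $s\ge2$.
Papadima and Suciu \cite{PS} found that $H_1(J_n^2;\BQ)$ is finite
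dimensional for $n\ge5$. Ershov and He \cite{EH} proved that $J_n^2$ is
finitely generated for $n\geq 4$. Church, Ershov and Putman \cite{CEP}
did the same for $J_n^s$ with $n\ge 2s+3$.

For non-trivial finite $G$, the group
\[
\Gamma=\{\phi\in\Aut F\mid \pi\phi=\pi\}
\]
has finite index in $\Aut F$ and acts on $H_1(R)$ with kernel $J_R^1$.
Grunewald and Lubotzky \cite{GL} proved that the image is essentially an
arithmetic group, provided that $n\ge 4$ and $R$ contains a primitive
element. The kernel has remained much less accessible. Apart from the
cover of degree two, which is examined closely in \cite{GL}, no analogue
of Magnus's theorem appears to be in the literature. The arguments of
\cite{EH,CEP} begin from such a theorem. For the infinite cover $R=[F,F]$,
the kernel of the Magnus representation is not finitely generated; see
\cite{CF}.

Two pieces of notation are needed for the main theorem. For a finite group
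$G$, let $m(G)$ be the largest size of a generating set from which no
element can be removed. Let
\[
N^s=\{\phi\in\Aut F\mid \phi(w)w^{-1}\in\gamma_{s+1}R \text{ for all } w\in F\}.
\]
This is the subgroup of $J_R^s$ which acts trivially on the whole
virtually nilpotent group $F/\gamma_{s+1}R$.

\begin{thm}\label{thm:main}
Let $G$ be a finite group, let $m=m(G)$, and assume that
\[
n\ge 2m^2+4m+6 .
\]
Let $R$ be the kernel of any epimorphism $F_n\to G$. Then $J_R^s$ is
finitely generated for every $s\ge1$. More generally, every subgroup of
$J_R^1$ which contains some $N^s$ is finitely generated.
\end{thm}

\begin{remark}
The number $m(G)$ is at most $\log_2|G|$. For a $p$-group it is the
minimal number of generators, so that the bound does not involve the
degree of the cover. For example, $n\ge12$ suffices for all cyclic covers
of prime power degree, and $n\ge6$ suffices for the trivial cover.
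\end{remark}

The theorem passes to the individual pieces of the homology of a cover.

\begin{cor}\label{cor:classes}
Under the hypotheses of Theorem \ref{thm:main}, the pointwise stabilizer
in $\Gamma$ of any subset of $H_1(R;\BQ)$ is finitely generated. This
applies to the kernel of the action of $\Gamma$ on any isotypic component
of $H_1(R;\BQ)$, and on the rational homology of any intermediate cover,
regular or not.
\end{cor}

Finiteness of the cover cannot be dropped.

\begin{prop}\label{prop:infinite}
If $n\geq 2$ and $R$ is a non-trivial normal subgroup of infinite index in
$F_n$, then no $J_R^s$ is finitely generated.
\end{prop}

Magnus also showed that $IA_n$ is the normal closure of one partial
conjugation. The following counterpart for covers is the central step
towards Theorem \ref{thm:main}. Here and below, an automorphism fixes
every basis element whose image is not specified.

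\begin{thm}\label{thm:normal}
Under the hypotheses of Theorem \ref{thm:main}, let $X$ be a basis as in
Lemma \ref{lem:basis}, with $y_1,y_2\in X\cap R$. Let $H$ be the normal
closure in $\Gamma$ of the automorphism
$\alpha:y_1\mapsto y_2y_1y_2^{-1}$. Then $H$ is a finitely generated
subgroup of $N^1$, and $N^1/H$ is finitely generated and virtually
abelian.
\end{thm}

The paper is arranged as follows. Section \ref{sec:prelim} sets up Fox
derivatives, twist groups and the Johnson homomorphisms of a cover.
Generators for $\Gamma$ are found in Section \ref{sec:gens}. The group $H$
is shown to be finitely generated in Section \ref{sec:H}, and $\Gamma/H$
is analyzed in Section \ref{sec:quotient}. Characters of $H$ are treated
in Section \ref{sec:characters}. Section \ref{sec:last} completes the
proofs, and Section \ref{sec:comparison} records the sources of the
methods.

The proofs use the rank hypothesis in an essential way. In particular,
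they say nothing about characteristic covers such as the mod $p$ homology
cover, for which $m(G)=n$. The following is left open.

\begin{conj*}
There is an integer $n_0$ such that, for $n\geq n_0$, the group $J_R^s$ is
finitely generated for every normal subgroup $R$ of finite index in $F_n$
and every $s\geq 1$.
\end{conj*}

\section{Twist groups and the Johnson homomorphisms}\label{sec:prelim}

From here until the proof of Proposition \ref{prop:infinite}, the
hypotheses of Theorem \ref{thm:main} are in force. Put
\[
\Lambda=\BZ G,\qquad M=R/[R,R],\qquad \Pi=F/[R,R],\qquad N=N^1 .
\]
Conjugation makes $M$ a left $\Lambda$-module. The group $\Gamma$ acts on
$M$ by $\Lambda$-linear maps, and $N$ is the kernel of its action on
$\Pi$. An element of $R$ and its class in $M$ are denoted by the same
symbol.

Call a subset of $F$ \emph{full} if its image generates $G$. For a free
factor $C$, let $M_C$ be the image of $C\cap R$ in $M$. The next lemma is
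read off from the cover of a wedge of graphs.

\begin{lem}\label{lem:split}
Suppose that $F=C*\langle x_1,\dots,x_k\rangle$, with $C$ full and
$x_1,\dots,x_k$ elements of $R$ freely generating the second factor. Then
$R$ is the free product of $C\cap R$ and the cyclic groups on the elements
$cx_ic^{-1}$, where $c$ runs over a transversal for $C\cap R$ in $C$.
Consequently $M_C$ is the abelianization of $C\cap R$, and
\[
M=M_C\oplus\Lambda x_1\oplus\cdots\oplus\Lambda x_k
\]
with each $\Lambda x_i$ free. The same holds with $F$ replaced by any
full free factor.
\end{lem}

\begin{lem}\label{lem:basis}
There is a basis $X$ of $F$ containing six elements $y_1,\dots,y_6$ of
$R$, such that $X$ remains full after the removal of $y_1,\dots,y_6$ and
of any $2m+3$ further elements.
\end{lem}

\begin{proof}
Any basis has a full subset $I$ with at most $m$ elements. Multiplying the
other basis elements by words in $I$ gives them arbitrary prescribed
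images in $G$. Since $n-m\ge(2m+3)m+6$, there is room for $2m+3$ further
copies of $\pi(I)$ and for six trivial images.
\end{proof}

Fix this basis, and call its elements \emph{letters}. Removing the $y_i$
and any four other letters leaves a full set. If $Z$ is a full set of
letters and $z\notin Z$, then $\bar z$ denotes an element of $R$ of the
form $zc$ with $c\in\langle Z\rangle$.

A \emph{derivation} is a function $f:F\to\Lambda$ with
$f(uv)=f(u)+\pi(u)f(v)$. Its values on a basis can be prescribed freely.
It factors through $\Pi$ and is $\Lambda$-linear on $M$. Derivations form
a right $\Lambda$-module, with basis the Fox derivatives $\partial_z$,
$z\in X$. The \emph{support} of $f$ is the set of letters on which it is
non-zero.

\begin{definition}
A \emph{wall} is a full free factor $A$ of corank one. A
\emph{complement} of $A$ is an element $x$ with $F=A*\langle x\rangle$. An
\emph{equation} of $A$ is a derivation $f$ which vanishes on $A$ and has
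$f(x)\in\pm G$. The \emph{twist group} $T(A)$ consists of the elements of
$N$ which fix $A$ pointwise.
\end{definition}

The complements of $A$ are the elements of $Ax^{\pm1}A$. Thus the
definition of an equation does not depend on $x$, and $x$ may be taken in
$R$. By Lemma \ref{lem:split}, the kernel on $M$ of an equation of $A$ is
$M_A$. Note also that $\phi T(A)\phi^{-1}=T(\phi A)$ for $\phi\in\Gamma$.

Each letter $z$ gives a wall $A_z=\langle X\setminus\{z\}\rangle$ with
equation $\partial_z$. A \emph{substitution of $z$} is an element of
$\Gamma$ which fixes $A_z$ pointwise.

\begin{lem}\label{lem:twist}
Let $x\in R$ be a complement of a wall $A$, and let $\mathcal R$ generate
$A\cap R$. Then $T(A)$ is generated by the automorphisms, fixing $A$,
given by
\[
x\mapsto rxr^{-1}\qquad\text{and}\qquad x\mapsto [r,r']x,
\qquad r,r'\in\mathcal R .
\]
In particular, $T(A)$ is finitely generated.
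\end{lem}

\begin{proof}
An element of $T(A)$ sends $x$ to $a^{-1}x^{\pm1}b$ with $a,b\in A$.
Applying an equation of $A$ shows that the exponent is $1$ and that
$a\in R$. Then $b\in R$, and $a=b$ in $M$. Hence $T(A)$ is isomorphic to
the group of pairs $(a,b)$ in $(A\cap R)\times(A\cap R)$ which agree in
the abelianization of $A\cap R$. This fibre product is generated by the
pairs $(r,r)$ and $([r,r'],1)$.
\end{proof}

Let $L_j[M]=\gamma_jR/\gamma_{j+1}R$, the $j$-th summand of the free Lie
algebra on $M$. The \emph{Johnson homomorphisms} of the cover are
\[
\tau_s:N^s\longrightarrow \Der(F,L_{s+1}[M]),\qquad
\tau_s(\phi)(w)=\phi(w)w^{-1},
\]
where the target is the group of derivations with values in the
$G$-module $L_{s+1}[M]$. The kernel of $\tau_s$ is $N^{s+1}$, and
$\tau_s(\psi\phi\psi^{-1})=\psi\circ\tau_s(\phi)\circ\psi^{-1}$ for
$\psi\in\Gamma$.

\begin{lem}\label{lem:johnson}
The group $N/N^s$ is nilpotent. The automorphism $t:y_5\mapsto y_1y_5$
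acts unipotently on each $N^s/N^{s+1}$.
\end{lem}

\begin{proof}
The group $N$ acts trivially on the target of $\tau_s$, which gives the
first statement. The automorphism $t$ is unipotent on $M$, and hence on
$L_{s+1}[M]$. Precomposition with $t$ changes a derivation $\delta$ only
on $y_5$, by adding $\delta(y_1)$, and so is also unipotent. The two
operations commute.
\end{proof}

The last preliminary is the theorem of Grunewald and Lubotzky
\cite[Theorem 1.4]{GL}. Let $\mathcal G$ be the algebraic group of
$G$-linear automorphisms of $M\otimes\BQ$. Let $\mathcal G^1$ be its
subgroup of elements of reduced norm one, so that
$\mathcal G/\mathcal G^1$ is abelian.

\begin{thm}[Grunewald-Lubotzky]\label{thm:GL}
If $n\ge4$ and $R$ contains an element of a basis of $F_n$, then the image
of $\Gamma$ in $\GL(M)$ meets $\mathcal G^1(\BZ)$ in a subgroup of finite
index in $\mathcal G^1(\BZ)$.
\end{thm}

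\begin{cor}\label{cor:fp}
The group $J_R^1$ lies in $\Gamma$, the quotient $J_R^1/N$ is finitely
generated abelian, and $\Gamma/N$ is finitely presented.
\end{cor}

\begin{proof}
Since $M$ contains a copy of $\Lambda$, the group $G$ acts faithfully on
$M$. Thus $J_R^1\subset\Gamma$. An automorphism of $\Pi$ which is trivial
on $M$ and on $G$ is given by a derivation $G\to M$, which proves the
second claim. By Theorem \ref{thm:GL}, $\Gamma/J_R^1$ is an extension of a
finitely generated abelian group by an arithmetic group. Arithmetic groups
are finitely presented \cite{Ra}.
\end{proof}

\section{Generators for $\Gamma$}\label{sec:gens}

The redundancy built into $X$ is used here to show that $\Gamma$ is
generated by automorphisms which move a single letter.

\begin{prop}\label{prop:gens}
The group $\Gamma$ is generated by the substitutions of the letters.
\end{prop}

\begin{proof}
Let $\Gamma_0$ be the subgroup which they generate. Regard
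$\beta\in\Aut F$ as a basis indexed by $X$. Begin with the following
observation.

\smallskip
$(*)$ \emph{Suppose that $\beta$ and $\beta'$ agree on $I\subset X$, that
$\beta(I)$ is full, and that $\pi\beta=\pi\beta'$. Then they are joined by
a sequence of automorphisms $\beta_j$, all agreeing on $I$ and satisfying
$\pi\beta_j=\pi\beta$, in which consecutive terms differ on at most one
letter.}
\smallskip

Without the condition on $\pi\beta_j$, such a sequence exists because the
pointwise stabilizer of $I$ in $\Aut F$ is generated by Nielsen moves and
inversions of the other letters \cite[Section 2]{SC}. Choose a word
$c(g)\in\langle\beta(I)\rangle$ over each $g\in G$, with $c(1)=1$.
Multiply each $\beta_j(z)$, $z\notin I$, on the right by the word $c(g)$
which corrects its image in $G$. This proves $(*)$. In particular, two
elements of $\Gamma$ which agree on a full set of letters lie in the same
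left coset of $\Gamma_0$.

Next attach a coset in $\Gamma/\Gamma_0$ to every $\beta\in\Aut F$. Call
$I\subset X$ \emph{admissible} for $\beta$ if $|I|\le 2m+2$ and $\beta(I)$
is full. Choose $\beta'\in\Aut F$ which agrees with $\beta$ on $I$ and
satisfies $\pi\beta'(z)=\pi(z)$ for $z\notin I$. The set
$\beta'(X\setminus I)$ is full, so some $\psi\in\Gamma$ agrees with
$\beta'$ outside $I$. Put $\kappa(\beta,I)=\psi\Gamma_0$.

This coset does not depend on $\psi$, since $X\setminus I$ is full. To see
that it does not depend on $\beta'$, it suffices by $(*)$ to change
$\beta'$ on one letter $z$. The two resulting elements $\psi$ then agree
on the full set $X\setminus(I\cup\{z\})$.

If $I\subset I'$ are admissible, a choice of $\beta'$ for $I'$ can be
altered on $I'\setminus I$ to give a choice for $I$. Hence
$\kappa(\beta,I)=\kappa(\beta,I')$. Every admissible set contains one with
at most $m$ elements, and the union of two such is admissible. Thus
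$\kappa(\beta)=\kappa(\beta,I)$ is independent of $I$.

Let $\nu$ be an elementary Nielsen transformation. Choose an admissible
set $I$ containing the letters, at most two, involved in $\nu$. Then $I$
is admissible for $\beta\nu$, and $\beta'\nu$ is a choice for $\beta\nu$
which agrees with $\beta'$ outside $I$. Hence
$\kappa(\beta\nu)=\kappa(\beta)$, and $\kappa$ is constant. Since
$\kappa(\psi)=\psi\Gamma_0$ for $\psi\in\Gamma$, it follows that
$\Gamma=\Gamma_0$.
\end{proof}

\section{On a normal subgroup}\label{sec:H}

Let $H_0$ be the subgroup generated by the groups $T(A_z)$, $z\in X$. It
is finitely generated by Lemma \ref{lem:twist}. Let $H\subset N$ be its
normal closure in $\Gamma$; Lemma \ref{lem:alpha} below identifies $H$
with the group in Theorem \ref{thm:normal}. The aim of this section is to
show that finitely many twist groups generate $H$.

Given a total order on $X$, write $F_{<z}$ for the subgroup generated by
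the letters preceding $z$.

\begin{definition}
A wall $A$ is \emph{triangular with pivot $x\in X$} if, for some order on
$X$, the letters preceding $x$ form a full set, and $A$ is generated by
these letters together with one element
\[
u_z\in F_{<z}\,z^{\pm1}F_{<z}
\]
for each letter $z>x$. The letter $x$ is then a complement of $A$.
\end{definition}

Triangular walls are constructed as follows. Let $f$ be a derivation with
$f(x)\in\pm G$ which vanishes on a full set $Z$ of letters. Then $f$ maps
$\langle Z,x\rangle\cap R$ onto $\Lambda$. For each letter
$z\notin Z\cup\{x\}$ choose $w_z\in\langle Z,x\rangle\cap R$ with
$f(w_z)=-f(z)$, taking $w_z=1$ when $f(z)=0$. The wall generated by $Z$
and the elements $w_zz$ has equation $f$, and is called a \emph{flat wall
with pivot $x$}. It is the image of $A_x$ under an element of $\Gamma$. It
is triangular for every order in which the letters preceding $x$ include
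$Z$ and lie outside the support of $f$.

\begin{lem}\label{lem:recognition}
Two triangular walls with a common equation $f$ lie in the same orbit of
$H_0$.
\end{lem}

\begin{proof}
Suppose first that the walls $A$ and $A'$ are triangular for the same
order and pivot $x$. Let $Z$ be the set of letters preceding $x$, and let
$u_z$, $u'_z$ be the respective generators. Let $z$ be the first letter
for which $u_z\ne u'_z$. Let $B$ be generated by $Z$ and the earlier,
common, generators, so that $F_{<z}=B*\langle x\rangle$.

After inverting $u_z$ and $u'_z$ if necessary, and multiplying them on
both sides by elements of $\langle Z\rangle$, assume that they lie in $R$
and that $\partial_z(u_z)=\partial_z(u'_z)=1$. By Lemma \ref{lem:split},
the class $u'_z-u_z\in M$ lies in $M_{F_{<z}}$. It is killed by $f$, so it
lies in $M_B$. After multiplying $u'_z$ by an element of $B\cap R$, assume
that $u_z=u'_z$ in $M$.

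The automorphism $h$ which fixes $A_z$ pointwise and sends $u_z$ to $u'_z$
then belongs to $T(A_z)$. The wall $hA$ is triangular for the same order
and has equation $f$. Its generators agree with those of $A'$ up to and
including the letter $z$. Induction on $z$ finishes this case.

It follows that any triangular wall is equivalent to a flat wall with the
same pivot and equation. All flat walls with pivot $x$ and equation $f$
are triangular for one order, namely an order beginning with the set $Z$
of all letters outside the support, followed by $x$. So they are
equivalent to each other.

Finally, let $x'$ be the pivot of another triangular wall with equation
$f$. Both $f(x)$ and $f(x')$ lie in $\pm G$. Thus a flat wall with pivot
$x$ can be built with $w_{x'}=c\,\bar x^{\pm1}c^{-1}$ for some
$c\in\langle Z\rangle$. The letter $x$ occurs exactly once in $w_{x'}x'$,
so this wall is also triangular with pivot $x'$, for an order beginning
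$Z<x'<x$.
\end{proof}

The next lemma is a non-abelian form of additivity in the equation.

\begin{lem}\label{lem:three}
Let $F=C*\langle x,z_1,z_2,z_3\rangle$, with $C$ full and
$x,z_1,z_2,z_3\in R$. Let $f,f_1,f_2,f_3$ be the derivations which vanish
on $C$ and are dual to $x,z_1,z_2,z_3$. Put
$C_i=\langle C,z_j : j\ne i\rangle$ and
\[
A=\langle C,z_1,z_2,z_3\rangle,\qquad
A_i'=\langle C_i,x\rangle,\qquad
A_i''=\langle C_i,xz_i\rangle .
\]
These walls have equations $f$, $f_i$ and $f-f_i$, respectively. The group
$T(A)$ lies in the group generated by the six groups $T(A_i')$ and
$T(A_i'')$.
\end{lem}

\begin{proof}
The equations are immediate. Take the generators of $A\cap R$ provided by
Lemma \ref{lem:split}. Any two of them, $r$ and $r'$, lie in a common
$C_i$. Put $v=xz_i$, so that $F=C_i*\langle x,v\rangle$. All automorphisms
in this proof fix $C_i$.

Let $c=[r,r']$. The generator $(x,z_i)\mapsto(cx,z_i)$ of $T(A)$ sends
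$(x,v)$ to $(cx,cv)$. It is the product of $(x,v)\mapsto(cx,v)$, which
lies in $T(A_i'')$, and $(x,v)\mapsto(x,cv)$, which lies in $T(A_i')$.

Conjugating both $x$ and $z_i$ by $r$ is the same as conjugating both $x$
and $v$ by $r$. This automorphism therefore lies in $T(A_i'')T(A_i')$. It
differs from the generator $(x,z_i)\mapsto(rxr^{-1},z_i)$ of $T(A)$ by an
element of $T(A_i')$. Now apply Lemma \ref{lem:twist}.
\end{proof}

Call a derivation \emph{basic} if its support has at most three letters
and its values on these letters lie in $\pm G$. Let $H_1$ be generated by
the twist groups of all triangular walls which have a basic equation. Then
\[
H_0\subset H_1\subset H .
\]
There are finitely many basic derivations. So $H_1$ is finitely generated,
by Lemmas \ref{lem:twist} and \ref{lem:recognition}.

\begin{lem}\label{lem:four}
If a triangular wall $A$ has an equation $f$ whose support has at most
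four letters, then $T(A)\subset H_1$.
\end{lem}

\begin{proof}
For $\lambda\in\Lambda$, let $\|\lambda\|$ be the sum of the absolute
values of its coefficients, and put $\|f\|=\sum_{z\in X}\|f(z)\|$. Argue
by induction on $\|f\|$ and, for fixed $\|f\|$, by descending induction on
the size of the support. Assume that $f$ is not basic.

Let $x$ be the pivot. After multiplying $f$ on the right by an element of
$\pm G$, assume that $f(x)=1$. By Lemma \ref{lem:recognition}, $A$ may be
replaced by any flat wall with equation $f$. For $z\ne x$ in the support,
its generator may be taken to be $u_z=w_z\bar z\in R$.

\emph{Case 1: the support is $\{x,z_1,z_2,z_3\}$.} Let $Z$ consist of all
other letters. Choose signs $\epsilon_i$ and elements $g_i\in G$ with
$\|f(z_i)-\epsilon_ig_i\|<\|f(z_i)\|$, and choose $c_i\in\langle Z\rangle$
over $g_i$. Apply Lemma \ref{lem:three} to $C=\langle Z\rangle$ and the
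elements
\[
\bar x,\qquad c_i^{-1}u_{z_i}^{\epsilon_i}c_i\quad (i=1,2,3).
\]
The dual derivations are $f$ and $f_i=\partial_{z_i}\epsilon_ig_i$. The
wall $A_i'$ is $A_{z_i}$. The wall $A_i''$ is triangular with pivot $x$,
and its equation $f-f_i$ has smaller norm and no larger support. The claim
follows by induction.

\emph{Case 2: the support has at most three letters.} Some letter $z$ has
$\|f(z)\|\ge2$. Choose $\epsilon g\in\pm G$ with
$\|f(z)-\epsilon g\|=\|f(z)\|-1$. Three of the letters $y_1,\dots,y_6$ lie
outside the support, say $y_1,y_2,y_3$. Let $Z$ consist of the remaining
letters outside the support. Choose $c\in\langle Z\rangle$ over $g$, and
replace the generator $u_z$ of $A$ by
\[
c\,y_1^{-\epsilon}y_2^{-\epsilon}y_3^{-\epsilon}c^{-1}u_z .
\]
Let $C$ be generated by $Z$, this new element, and $u_{z'}$ if the support
has a third letter $z'$. Apply Lemma \ref{lem:three} to $C$ and the
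elements $\bar x,y_1,y_2,y_3$. The dual derivations are $f$ and
\[
f_i=\partial_{y_i}+\partial_z\epsilon g .
\]

The wall $A_i'$ contains every letter other than $y_i$ and $z$. It is
triangular with pivot $y_i$, for an order ending $y_i<z$, and $f_i$ is
basic. The wall $A_i''$ is triangular with pivot $x$, for an order
beginning $Z<x<y_1<y_2<y_3$. Its equation $f-f_i$ has the same norm as
$f$, and its support has one more letter. Again the claim follows by
induction.
\end{proof}

\begin{prop}\label{prop:Hfg}
The groups $H$ and $H_1$ are equal. Thus $H$ is finitely generated.
\end{prop}

\begin{proof}
By Proposition \ref{prop:gens}, it suffices to show that
$\nu H_1\nu^{-1}\subset H_1$ for each substitution $\nu$ of a letter $z$.
Let $f$ be a non-zero basic derivation. The first step is to find one flat
wall $A$ with equation $f$ such that $T(\nu A)\subset H_1$.

If the support of $f$ is $\{z\}$, then $A=A_z$ is fixed by $\nu$.
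Otherwise choose a pivot $x\ne z$, and build a flat wall $A$ from a full
set $Z$ which does not contain $z$. Use an order beginning with $Z<x$ and
ending with $z$. The automorphism $\nu$ fixes all the generators of $A$
except $w_zz$, which it sends into $F_{<z}z^{\pm1}F_{<z}$. Hence $\nu A$
is triangular. Its equation $f\circ\nu^{-1}$ agrees with $f$ on every
letter except $z$, so Lemma \ref{lem:four} applies.

When $f$ is a Fox derivative $\partial_x$, the only flat wall is $A_x$.
Therefore $\nu H_0\nu^{-1}\subset H_1$. For general basic $f$, every
triangular wall with equation $f$ has the form $hA$ with $h\in H_0$. The
group $\nu T(hA)\nu^{-1}$ is the conjugate of $T(\nu A)$ by
$\nu h\nu^{-1}\in H_1$, and so lies in $H_1$.
\end{proof}

\section{The quotient group}\label{sec:quotient}

In this section the group $\overline\Gamma=\Gamma/H$ is shown to behave
like a Steinberg group. It acts on $\Pi$ and on $M$. Since
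$T(A_z)\subset H$, the following principle is available.

\smallskip
(P) \emph{Two substitutions of the same letter which induce the same map
on $\Pi$ are equal in $\overline\Gamma$.}
\smallskip

For a letter $z$ and $v\in M_{A_z}$, let $e(z,v)\in\overline\Gamma$ be the
class of $z\mapsto wz$, where $w\in A_z\cap R$ represents $v$. By (P) it
is well defined, and it is additive in $v$. It acts on $\Pi$ by
\[
u\mapsto(\partial_z(u)v)\cdot u .
\]
If $v$ is also killed by $\partial_{z'}$, then $w$ may be chosen without
the letter $z'$, by Lemma \ref{lem:split}.

\begin{lem}\label{lem:relations}
The following relations hold in $\overline\Gamma$.
\begin{enumerate}
\item If $\phi\in\Gamma$ preserves $A_z$, then
$\phi\, e(z,v)\,\phi^{-1}=e(z,\eta\,\phi(v))$, where
$\eta=\partial_z(\phi^{-1}z)\in\pm G$.
\item If $\nu$ is a substitution of a letter $z'\ne z$, and
$\partial_z(v)=\partial_{z'}(v)=0$, then
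$\nu^{-1}e(z,v)\nu=e(z,v)\,e(z',\lambda v)$, where
$\lambda=\partial_z(\nu z')$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1) the left side is represented by a substitution of $z$. Since
$\partial_z\circ\phi^{-1}=\partial_z\eta$, both sides act identically on
$\Pi$, and (P) applies.

In (2), represent $e(z,v)$ by $\varepsilon:z\mapsto wz$ with
$w\in A_z\cap A_{z'}$. Then $\varepsilon^{-1}\nu^{-1}\varepsilon\nu$ is a
substitution of $z'$. Since $\nu$ fixes $v$ and
$\partial_z\circ\nu=\partial_z+\partial_{z'}\lambda$, this substitution
acts on $\Pi$ as $e(z',\lambda v)$ does. Apply (P) again.
\end{proof}

Write $y=y_1$, $y'=y_2$, $x=y_5$ and $B=A_y\cap A_{y'}$. Define subgroups
of $\overline\Gamma$, with $\lambda$ ranging over $\Lambda$, by
\begin{align*}
U&=\langle e(z,\lambda y) : z\ne y\rangle,\\
V&=\{e(y,v): v\in M_{A_y}\},\\
U'&=\langle e(z,v): z\ne y,y',\ v\in\Lambda y+\Lambda y'\rangle,\\
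V'&=\langle e(y,v),\,e(y',v): v\in M_B\rangle,\\
S&=\langle e(y,\lambda y'),\,e(y',\lambda y)\rangle .
\end{align*}
Let $P$ be the image of the stabilizer of $A_x$ in $\Gamma$. Let $L$ be
generated by the classes of two kinds of substitutions: those of letters
$z\ne y$ which preserve $A_y$, and those of the form
$y\mapsto ay^{\pm1}a^{-1}$ with $a\in A_y$. All of these preserve $A_y$
and $\Lambda y$.

\begin{lem}\label{lem:parabolic}
\
\begin{enumerate}
\item The group $U$ is abelian and is contained in $P$.
\item The group $L$ normalizes $U$ and $V$. The group $S$ normalizes $U'$
and $V'$.
\item There are inclusions $U\subset U'S$, $V\subset V'S$, $U'\subset UL$
and $V'\subset VL$.
\item The groups $U$, $L$ and $S$ generate $\overline\Gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
The generators of $U$ commute by Lemma \ref{lem:relations}(2). They have
representatives $z\mapsto wz$ with $w\in A_x$, and these preserve $A_x$.
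This proves (1).

Lemma \ref{lem:relations}(1) shows that $L$ normalizes $V$. A generator of
$L$ of the first kind conjugates $e(z,\lambda y)$ into $U$. This is Lemma
\ref{lem:relations}(1) if it is a substitution of $z$, and Lemma
\ref{lem:relations}(2) otherwise. For a generator of the second kind, (P)
allows $a$ to be taken in $A_z$, and then Lemma \ref{lem:relations}(1)
applies.

Likewise, for $z\ne y,y'$, each generator of $S$ has a representative
which preserves $A_z$. Hence $S$ normalizes $U'$. It normalizes $V'$ by
additivity and Lemma \ref{lem:relations}(2). This proves (2), and (3) is
now checked on generators.

For (4), note that $e(y',v)\in L$ for $v\in M_B$, and that it conjugates
$e(y,y')$ to $e(y,y'+v)$. As $M_{A_y}=\Lambda y'\oplus M_B$, it follows
that $V\subset\langle L,S\rangle$. A substitution of $y$ has the form
$y\mapsto(ay^{\pm1}a^{-1})(ab)$ with $ab\in R$, and its class lies in
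$LV$.

Now let $\nu$ be a substitution of $z\ne y$. Let $\nu_0$ be the
substitution obtained by deleting $y$ from the word $\nu(z)$. Then $\nu_0$
represents an element of $L$, and $\nu_0^{-1}\nu$ multiplies $z\in\Pi$ by
an element of $\Lambda y$. By (P), the class of $\nu_0^{-1}\nu$ lies in
$U$. Proposition \ref{prop:gens} completes the proof.
\end{proof}

The ring $\Lambda$ is finite over $\BZ$, and so has stable rank at most
two \cite{Bass}. Explicitly, if $a_1,a_2,c$ generate the unit left ideal,
then so do $a_1+t_1c$ and $a_2+t_2c$ for suitable $t_1,t_2\in\Lambda$.

\begin{prop}\label{prop:DV}
There is a decomposition $\overline\Gamma=U\cdot V\cdot L\cdot P$.
\end{prop}

\begin{proof}
The set $\mathcal A=UVLP$ is invariant under left multiplication by $U$
and $L$. By Lemma \ref{lem:parabolic}(4), it remains to prove invariance
under $S$. Let $g=uv\ell p\in\mathcal A$. The linear map
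$f=\partial_x\circ\ell^{-1}$ sends
\[
M_{A_y}=\Lambda y'\oplus\Lambda y_3\oplus\Lambda y_4\oplus M'
\]
onto $\Lambda$, where $M'$ comes from the remaining letters. Thus
$f(y_3)$, $f(y_4)$ and some element $c=\mu f(y')+f(v')$, with $v'\in M'$,
generate the unit left ideal. Choose $t_1,t_2$ by the stable rank
condition, and put
\[
h_+=e(y_3,t_1\mu y')\,e(y_4,t_2\mu y')\in U'\cap L .
\]
Then $f\circ h_+$ maps $M_B$ onto $\Lambda$. Choose $w\in M_B$ with
$f(h_+(y'+w))=0$, and put $h_-=e(y',w)\in V'\cap L$. Write
$\ell=h_+h_-\ell'$. Then $\ell'\in L$ and
\begin{equation}\label{eq:reduced}
\partial_x(\ell'^{-1}y')=f(h_+h_-y')=0 .
\end{equation}

The inclusion $\ell'^{-1}S\ell'\subset P$ follows. Indeed, $\ell'^{-1}$
conjugates $e(y',\lambda y)$ into $U\subset P$. It conjugates
$e(y,\lambda y')$ to an element $e(y,w')$ with $\partial_x(w')=0$, by
\eqref{eq:reduced}. Such an element has a representative preserving $A_x$.
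Therefore
\[
g=(uh_+)(h_+^{-1}vh_+)h_-\ell'p\ \in\ (U'S)(V'S)\ell'P=U'V'\ell'P .
\]
The set $U'V'\ell'P$ is invariant under left multiplication by $S$. It is
contained in $(UL)(VL)P=\mathcal A$. Hence $Sg\subset\mathcal A$.
\end{proof}

\begin{prop}\label{prop:central}
Every element of $N/H$ commutes with $e(x,y)$.
\end{prop}

\begin{proof}
Let $\phi\in N/H$. Since $L$ normalizes $V$, Proposition \ref{prop:DV}
gives $\phi\in UL\cdot e(y,w)\cdot P$ for some $w\in M_{A_y}$. Write
$w=\lambda x+w'$ with $\partial_x(w')=0$. Then $e(y,w')\in P$, and so
\[
\phi=q\,e(y,\lambda x)\,p,\qquad q\in UL,\quad p\in P .
\]
As $\phi$ acts trivially on $M$, the equality $p^{-1}(y-\lambda x)=q(y)$
holds. The right side lies in $\Lambda y\subset M_{A_x}$, and $p$
preserves $M_{A_x}$. Thus $\lambda=0$ and $\phi=qp$.

By Lemma \ref{lem:relations}(1), $p\,e(x,y)\,p^{-1}=e(x,v)$ for some $v$.
By Lemma \ref{lem:parabolic}, $q^{-1}e(x,y)\,q$ is a product
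$\prod_{z\neq y} e(z,v_z)$ with $v_z\in\Lambda y$. The two elements act
identically on $\Pi$. Evaluating on the letters gives $v_x=v$, and $v_z=0$
for $z\ne x$. So the two elements are equal, which is the assertion.
\end{proof}

Let $E$ be the normal closure of $e(x,y)$ in $\overline\Gamma$.

\begin{lem}\label{lem:E}
The group $E$ contains every $e(z,v)$ and has finite index in
$\overline\Gamma$. Modulo $E$, every substitution of a letter $z$ equals
one of the form $\bar z\mapsto a\bar z^{\pm1}a^{-1}$, where $\bar z$ and
$a$ may be formed from any full set of letters other than $z$.
\end{lem}

\begin{proof}
Permutations of $y_1,\dots,y_6$ lie in $\Gamma$, so $E$ contains all
$e(y_i,y_j)$. Given $z$, choose distinct $y_i,y_j\ne z$. By Lemma
\ref{lem:relations}(2), the commutator of $e(y_i,y_j)$ with
$e(z,\lambda y_i)$ is $e(z,\lambda y_j)^{\pm1}$. Conjugating $e(z,y_j)$ by
$e(y_j,v)$, where $v\in M_{A_z\cap A_{y_j}}$, gives $e(z,y_j+v)$. Hence
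$E$ contains every $e(z,v)$.

A substitution $\nu$ of $z$ with $\partial_z(\nu z)=1$ has
$\nu(z)z^{-1}\in M_{A_z}$, and so represents some $e(z,v)$ by (P). Thus
the class of a substitution $\nu$ modulo $E$ depends only on
$\partial_z(\nu z)\in\pm G$. Every value is taken by a substitution of the
stated form. For two different letters, such representatives can be formed
from a full set avoiding both, and then they commute. By Proposition
\ref{prop:gens}, $\overline\Gamma/E$ is generated by finitely many
pairwise commuting finite subgroups.
\end{proof}

\begin{cor}\label{cor:NH}
The group $N/H$ is finitely generated and virtually abelian.
\end{cor}

\begin{proof}
The centralizer of $N/H$ is normal in $\overline\Gamma$, so it contains
$E$ by Proposition \ref{prop:central}. Thus $K=E\cap(N/H)$ is central in
$E$, and it has finite index in $N/H$. The group $E$ is finitely
generated. The quotient $E/K$ has finite index in $\Gamma/N$, and so is
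finitely presented by Corollary \ref{cor:fp}. Hence $K$ is finitely
generated as a normal subgroup of $E$. Being central, it is finitely
generated.
\end{proof}

\section{Characters of $H$}\label{sec:characters}

The descent through the filtration uses the invariant of Bieri, Neumann
and Strebel. Let $K$ be a group with a finite symmetric generating set. A
non-zero homomorphism $\chi:K\to\BR$ belongs to $\Sigma^1(K)$ if the
subgraph of the Cayley graph spanned by $\{\chi\ge0\}$ is connected. The
\emph{commuting graph} of a subset of a group has that subset as its
vertex set, with an edge joining any two commuting elements.

\begin{thm}\label{thm:BNS}
Let $K$ be finitely generated and let $\chi:K\to\BR$ be non-zero.
\begin{enumerate}
\item \cite[Theorem B1]{BNS} A subgroup containing $[K,K]$ is finitely
generated if and only if every non-zero character vanishing on it lies in
$\Sigma^1(K)$.
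\item \cite{KMM}, \cite[Section 2]{CEP} If $K$ has a finite generating set
with connected commuting graph on which $\chi$ is nowhere zero, then
$\chi\in\Sigma^1(K)$.
\item \cite[Section A3]{St} Suppose that there is $k\in K$ with
$\chi(k)>0$ such that, for each generator $a$, some edge path from $k$ to
$ak$ satisfies $\chi>\min(0,\chi(a))$ throughout. Then
$\chi\in\Sigma^1(K)$.
\end{enumerate}
\end{thm}

Let $\widetilde E\subset\Gamma$ be the preimage of $E$. Write
$\alpha_{ij}$ for the automorphism $y_i\mapsto y_jy_iy_j^{-1}$, so that
$\alpha=\alpha_{12}$. Let $\mathcal C$ be the conjugacy class of $\alpha$
in $\Gamma$. It contains all the $\alpha_{ij}$.

\begin{lem}\label{lem:alpha}
The set $\mathcal C$ generates $H$, its commuting graph is connected, and
$\widetilde E$ acts transitively on it.
\end{lem}

\begin{proof}
For $z\neq y_1$, exchanging $\bar z$ and $y_1$ carries $A_z$ to $A_{y_1}$.
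So $H$ is the normal closure of $T(A_{y_1})$. For $r\in A_{y_1}\cap R$,
let $\alpha_r$ be the automorphism $y_1\mapsto ry_1r^{-1}$. The other
generators in Lemma \ref{lem:twist} are obtained as commutators of the
$\alpha_r$ with substitutions $y_1\mapsto r'y_1$. By Lemma
\ref{lem:split}, $A_{y_1}\cap R$ is generated by the elements $cy_2c^{-1}$
and $wy_2$, where $c,w\in A_{y_1}\cap A_{y_2}$ and $w\in R$. For each such
element $r$, the automorphism $\alpha_r$ is the conjugate of $\alpha$ by
the substitution $y_2\mapsto r$. Hence $\mathcal C$ generates $H$.

The elements $\alpha_{ij}$ and $\alpha_{kl}$ commute when the four indices
are distinct. Thus all the $\alpha_{ij}$ lie in one component of the
commuting graph. The substitutions of $z$ are generated by
\[
\bar z\mapsto r\bar z,\qquad \bar z\mapsto\bar z r,\qquad
\bar z\mapsto a\bar z^{\pm1}a^{-1}.
\]
Here $\bar z$ and $a$ are formed from the letters other than
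$z,y_1,\dots,y_6$, and $r$ is either a word in those letters lying in $R$
or an element $ay_ia^{-1}$. Each of these generators involves at most two
of the $y_i$. It therefore commutes with some $\alpha_{kl}$, and preserves
the component. By Proposition \ref{prop:gens}, $\Gamma$ preserves the
component, so the graph is connected.

Finally, consider the generators of $\Gamma/\widetilde E$ given by Lemma
\ref{lem:E}. Those belonging to letters $z\ne y_1,y_2$ have
representatives commuting with $\alpha$. For $i=1,2$, the automorphism
$(y_i,y_3)\mapsto(y_3,y_i^{-1})$ is a product of Nielsen moves on $y_i$
and $y_3$, and these lie in $\widetilde E$ by (P) and Lemma \ref{lem:E}.
It conjugates substitutions of $y_i$ to substitutions of $y_3$. Hence the
centralizer of $\alpha$ maps onto $\Gamma/\widetilde E$, and
$\widetilde E$ is transitive on $\mathcal C$.
\end{proof}

\begin{prop}\label{prop:sigma}
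Every non-zero character of $H$ which vanishes on $H\cap N^s$ lies in
$\Sigma^1(H)$.
\end{prop}

\begin{proof}
Let $W=\Hom(H/(H\cap N^s),\BR)$. This is a finite dimensional
representation of $\Gamma$ on which $H$ acts trivially. The automorphism
$t$ of Lemma \ref{lem:johnson} represents $e(x,y)$ and acts unipotently on
$W$. Thus the image of $\widetilde E$ in $\GL(W)$ is generated by
unipotent matrices. Its Zariski closure is connected, and hence
irreducible.

By Proposition \ref{prop:Hfg} and Lemma \ref{lem:alpha}, $H$ has a finite
generating set $\mathcal C_0\subset\mathcal C$ with connected commuting
graph. Let $0\ne\chi\in W$. For each $a\in\mathcal C_0$, the condition
$\chi(\psi a\psi^{-1})\ne0$ on $\psi\in\widetilde E$ is Zariski open. It
holds for some $\psi$, since the conjugates of $a$ under $\widetilde E$
generate $H$. By irreducibility, one $\psi$ satisfies all of these
conditions. Apply Theorem \ref{thm:BNS}(2) to the generating set
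$\psi\,\mathcal C_0\psi^{-1}$.
\end{proof}

\section{The last step}\label{sec:last}

Proposition \ref{prop:sigma} deals with the first stage of a nilpotent
quotient. The later stages follow from a general lemma which requires no
commuting elements.

\begin{lem}\label{lem:nilpotent}
Let $K\to\mathcal N$ be an epimorphism of groups, and let $K_j$ be the
preimage of $\gamma_j\mathcal N$. If $j\ge2$ and $K_j$ is finitely
generated, then $K_{j+1}$ is finitely generated.
\end{lem}

\begin{proof}
Let $\chi$ be a non-zero character of $K_j$ which vanishes on $K_{j+1}$.
It is invariant under conjugation by $K$. Choose $b\in K$ and
$c\in K_{j-1}$ with $\delta=\chi([b,c])>0$. For $r\ge1$ put
$k=[b^r,c^r]$. Commutators are bilinear modulo $K_{j+1}$, so
$\chi(k)=r^2\delta$.

Fix a finite symmetric generating set of $K_j$. For each generator $a$ and
each $u\in\{b^{\pm1},c^{\pm1}\}$, choose a word representing $u^{-1}au$.
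Let $D$ bound $|\chi|$ on all prefixes of these words. Substituting the
words turns an edge path from $1$ to $g$ into an edge path from $1$ to
$u^{-1}gu$. It lowers the minimum of $\chi$ along the path by at most $D$.

Apply this operation $4r$ times to the edge from $1$ to a generator $a$,
so as to conjugate by $k$. Then translate on the left by $k$. The result
is a path from $k$ to $ak$ on which
\[
\chi\ \ge\ \min(0,\chi(a))+r^2\delta-4rD .
\]
For large $r$, Theorem \ref{thm:BNS}(3) gives $\chi\in\Sigma^1(K_j)$. The
lemma follows from Theorem \ref{thm:BNS}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:normal}]
Combine Proposition \ref{prop:Hfg}, Corollary \ref{cor:NH} and Lemma
\ref{lem:alpha}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The group $\mathcal N=H/(H\cap N^s)$ is nilpotent by Lemma
\ref{lem:johnson}. The preimage of $[\mathcal N,\mathcal N]$ in $H$ is
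finitely generated by Proposition \ref{prop:sigma} and Theorem
\ref{thm:BNS}(1). Repeated use of Lemma \ref{lem:nilpotent} shows that
$H\cap N^s$ is finitely generated. The quotient $N^s/(H\cap N^s)$ embeds
in $N/H$, so it is finitely generated by Corollary \ref{cor:NH}. Hence
$N^s$ is finitely generated for every $s$.

In particular $N/N^s$ is a finitely generated nilpotent group. By
Corollary \ref{cor:fp}, $J_R^1/N^s$ is polycyclic. Every subgroup between
$N^s$ and $J_R^1$ is therefore finitely generated, and $J_R^s$ is such a
subgroup.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:classes}]
The stabilizer contains $J_R^1$, so it suffices to show that its image
$\Delta$ in $\GL(M)$ is finitely generated. By Theorem \ref{thm:GL},
$\Delta\cap\mathcal G^1$ is an arithmetic subgroup of the stabilizer of
the given classes in $\mathcal G^1$. It is thus finitely generated
\cite{Ra}. The quotient $\Delta/(\Delta\cap\mathcal G^1)$ embeds in an
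abelian quotient of $\Gamma$, and is also finitely generated. The rational
homology of an intermediate cover embeds $\Gamma$-equivariantly in
$H_1(R;\BQ)$ by the transfer.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:infinite}]
In this case $M$ has infinite rank. The usual Johnson homomorphism of the
free group $R$ maps $J_R^s$ to the abelian group $\Hom(M,L_{s+1}[M])$.
Conjugation by $c\in\gamma_sR$ lies in $J_R^s$, and maps to the bracket
with the class of $c$. The free Lie algebra on $M$ has trivial center, so
the image contains a copy of $L_s[M]$. That group has infinite rank.
\end{proof}

\section{Further comparison with earlier work}\label{sec:comparison}

Sections \ref{sec:H} and \ref{sec:quotient} are guided by the $K$-theory
of rings, with twist groups in the role of the root subgroups of an ideal.
Proposition \ref{prop:Hfg} is akin to the description of relative
elementary groups by a restricted family of conjugates, due to Stein, Tits
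and Vaserstein; see \cite{Va}. Proposition \ref{prop:DV} adapts the
Dennis-Vaserstein decomposition, and its proof follows the pattern of
\cite{ST,SS}. Its use in Proposition \ref{prop:central} is the classical
route from stability to the centrality of $K_2$. No presentation of the
arithmetic group in Theorem \ref{thm:GL} is needed. By contrast, the
proofs of Magnus's theorem in \cite{Magnus,DP} go through relations for
$\GL_n(\BZ)$ or the corresponding complex of partial bases.

The combination of commuting generators with Zariski irreducibility in
Proposition \ref{prop:sigma} is due to Church, Ershov and Putman
\cite{CEP}, building on \cite{EH}. The connectivity argument in Lemma
\ref{lem:alpha} is a device of Putman \cite{Pu}. In \cite{CEP} commuting
elements are found at each stage of the filtration, which is why the rank
there must grow with $s$. Lemma \ref{lem:nilpotent} uses instead the
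distortion of the center of a nilpotent group. A different criterion for
kernels of maps to nilpotent groups was given by Klinge \cite{Kl}.

Recent work on stronger finiteness properties concerns the trivial cover.
Ershov \cite{Er} proved that certain subgroups of $\Aut F_n$ containing
$IA_n$ are finitely presented. Gaifullin \cite{Ga} proved that the
homology of the Torelli group of a surface is finitely generated in a
stable range. The present paper proves finite generation only. Whether
$J_R^s$ is finitely presented for non-trivial $G$ and large $n$ is not
decided here.

\begin{thebibliography}{99}

\bibitem{Bass} H.~Bass, \emph{$K$-theory and stable algebra}, Publ. Math.
IH\'ES \textbf{22} (1964), 5--60.

\bibitem{BNS} R.~Bieri, W.~D.~Neumann and R.~Strebel, \emph{A geometric
invariant of discrete groups}, Invent. Math. \textbf{90} (1987), 451--477.

\bibitem{CEP} T.~Church, M.~Ershov and A.~Putman, \emph{On finite
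generation of the Johnson filtrations}, J. Eur. Math. Soc. \textbf{24}
(2022), 2875--2914.

\bibitem{CF} T.~Church and B.~Farb, \emph{Infinite generation of the
kernels of the Magnus and Burau representations}, Algebr. Geom. Topol.
\textbf{10} (2010), 837--851.

\bibitem{CHP} F.~R.~Cohen, A.~Heap and A.~Pettet, \emph{On the
Andreadakis-Johnson filtration of the automorphism group of a free group},
arXiv:1004.2435.

\bibitem{DP} M.~Day and A.~Putman, \emph{The complex of partial bases for
$F_n$ and finite generation of the Torelli subgroup of $\Aut(F_n)$},
arXiv:1012.1914.

\bibitem{Er} M.~Ershov, \emph{On finite presentability of some partial
Torelli subgroups of $\Aut(F_n)$}, arXiv:2601.01377.

\bibitem{EH} M.~Ershov and S.~He, \emph{On finiteness properties of the
Johnson filtrations}, Duke Math. J. \textbf{167} (2018), 1713--1759.

\bibitem{Ga} A.~A.~Gaifullin, \emph{Finite generation, algebraicity, and
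representation stability for homology of Torelli groups},
arXiv:2606.13517.

\bibitem{GL} F.~Grunewald and A.~Lubotzky, \emph{Linear representations of
the automorphism group of a free group}, Geom. Funct. Anal. \textbf{18}
(2009), 1564--1608.

\bibitem{Kl} K.~Klinge, \emph{Sigma invariants for partial orders on
nilpotent groups}, arXiv:2311.00620.

\bibitem{KMM} N.~Koban, J.~McCammond and J.~Meier, \emph{The BNS-invariant
for the pure braid groups}, Groups Geom. Dyn. \textbf{9} (2015), 665--682.

\bibitem{Magnus} W.~Magnus, \emph{\"Uber $n$-dimensionale
Gittertransformationen}, Acta Math. \textbf{64} (1935), 353--367.

\bibitem{PS} S.~Papadima and A.~I.~Suciu, \emph{Homological finiteness in
the Johnson filtration of the automorphism group of a free group},
arXiv:1011.5292.

\bibitem{Pu} A.~Putman, \emph{A note on the connectivity of certain
complexes associated to surfaces}, Enseign. Math. \textbf{54} (2008),
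287--301.

\bibitem{Ra} M.~S.~Raghunathan, \emph{A note on quotients of real
algebraic groups by arithmetic subgroups}, Invent. Math. \textbf{4}
(1968), 318--335.

\bibitem{SC} I.~Sadofschi Costa, \emph{The complex of partial bases of a
free group}, arXiv:1711.09954.

\bibitem{SS} S.~Sinchuk and A.~Smolensky, \emph{Decompositions of
congruence subgroups of Chevalley groups}, Internat. J. Algebra Comput.
\textbf{28} (2018), 935--958.

\bibitem{St} R.~Strebel, \emph{Notes on the Sigma invariants},
arXiv:1204.0214.

\bibitem{ST} A.~A.~Suslin and M.~S.~Tulenbaev, \emph{A theorem on
stabilization for Milnor's $K_2$ functor}, Zap. Nauchn. Sem. LOMI
\textbf{64} (1976), 131--152.

\bibitem{Va} L.~N.~Vaserstein, \emph{On the normal subgroups of $\GL_n$
over a ring}, Lecture Notes in Math. \textbf{854}, Springer, 1981,
456--465.

\end{thebibliography}

\end{document}
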